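\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\let\epsilon=\varepsilon
\newtheorem{theo}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
We show that for a Baire generic Sinai billiard with finite horizon, the billiard flow does not mix exponentially for any measure of maximal entropy. The same holds for every positive entropy equilibrium state of every H\"older potential. The obstruction is that lengths of closed orbits form clusters of almost full exponential size in super-exponentially short intervals. In particular, the count of closed orbits of a generic table has no power saving error term.
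\end{abstract}
\title[Failure of exponential mixing for Sinai billiard flows]{Generic failure of exponential mixing for the measure of maximal entropy of a Sinai billiard flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Consider $D$ convex scatterers in the torus $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and let $\Phi_t$ be the unit speed billiard flow in their complement.
\begin{assumption}
\label{ass}
The scatterers have $C^r$ boundaries of positive curvature, where $3\leq r\leq\infty$. Their lifts to the plane are pairwise disjoint, and the horizon is finite: every line meets the interior of some lift.
\end{assumption}
We identify a table with the support function $H\in C^r(\Theta)$ of its scatterers, where $\Theta$ is the disjoint union of $D$ circles. The tables satisfying Assumption \ref{ass} form an open set $\mathcal T^r\subset C^r(\Theta)$. A property is \emph{generic} if it holds on a residual subset of $\mathcal T^r$.

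Once incoming and outgoing vectors are identified, $\Phi_t$ is a continuous flow on a compact space. Its topological entropy is denoted by $h>0$.

\subsection{Rate of mixing}
A \emph{potential} is a H\"older function $V:\mathbb T^2\times\mathbb S^1\to\mathbb R$. Its pressure is
$$P(V):=\sup_\nu\Big(h_\nu(\Phi_1)+\int V\,d\nu\Big),$$
where $\nu$ ranges over invariant probability measures, and a maximizer is an \emph{equilibrium state}. For $V=0$ these are the measures of maximal entropy. We say that $\nu$ is \emph{exponentially mixing} if there is an integer $l\geq1$ such that
\begin{equation}
\label{eq:mix}
\Big|\int F_1\,(F_2\circ\Phi_t)\,d\nu-\int F_1\,d\nu\int F_2\,d\nu\Big|\leq l\,e^{-t/l}\|F_1\|_{C^l}\|F_2\|_{C^l}
\end{equation}
for all $t\geq0$ and all smooth $F_1,F_2$ supported away from the scatterers. This is implied by exponential mixing for H\"older observables.

The Liouville measure is exponentially mixing for every table, by the theorem of Baladi, Demers and Liverani \cite{BDL}. For hyperbolic flows without singularities, the method of Dolgopyat \cite{Dol} reaches other equilibrium states. Stoyanov \cite{Sto} applied it to open planar billiards, and Tsujii and Zhang \cite{TZ} proved exponential mixing for all H\"older potentials and all smooth mixing Anosov flows in dimension three.

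For the collision map of a Sinai billiard, the measure of maximal entropy was constructed by Baladi and Demers \cite{BD} under a sparse recurrence condition, which Climenhaga and Day \cite{CD} recently removed. Demers and Korepanov \cite{DK} obtained polynomial rates of mixing for it; see also the survey \cite{DL}. The flow always has a measure of maximal entropy (see \cite[\S1.1]{BD} and \cite{Car}). Baladi, Carrand and Demers \cite{BCD} showed that it is unique and Bernoulli under a sparse recurrence condition.

In their discussion of orbit counting for flows, Baladi and Demers \cite[\S1.1]{BD} expressed the expectation that exponential mixing for the measure of maximal entropy does not hold without further assumptions. We know of no earlier example of a table where it fails. We prove that failure is generic.

\begin{theo}
\label{theo:mix}
For a generic table in $\mathcal T^r$, no measure of maximal entropy of the billiard flow is exponentially mixing. More generally, for a generic table, no potential has an exponentially mixing equilibrium state of positive entropy.
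\end{theo}
The residual set does not depend on the potential. Positive entropy is automatic when $\sup V-\inf V<h$.

\subsection{Closed orbits}
An orbit is \emph{regular} if it is never tangent to a scatterer. Let $\pi(L)$ be the number of primitive regular closed orbits of length at most $L$. For negatively curved surfaces \cite{PS} and for open planar billiards \cite{Sto}, the corresponding counting function satisfies
\begin{equation}
\label{eq:POT}
\pi(L)=\mathrm{li}(e^{hL})+O(e^{(h-\delta)L})\quad\text{for some }\delta>0.
\end{equation}
Generic Sinai billiards behave differently.

\begin{theo}
\label{theo:cluster}
For a generic table in $\mathcal T^r$ the following holds. For all $\epsilon,A>0$, there are arbitrarily large $L$ such that at least $e^{(h-\epsilon)L}$ primitive regular closed orbits have length in $[L-e^{-AL},L+e^{-AL}]$.
\end{theo}

\begin{corr}[No power saving]
\label{corr}
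For a generic table in $\mathcal T^r$ and every $C^1$ function $f$ whose derivative grows at most exponentially,
$$\limsup_{L\to+\infty}\frac1L\log|\pi(L)-f(L)|\geq h.$$
In particular, \eqref{eq:POT} fails.
\end{corr}
Dolgopyat and Jakobson \cite{DJ} showed that a Baire generic negatively curved metric has extremely close pairs of lengths. The point of Theorem \ref{theo:cluster} is the size of the clusters.

These results concern the flow and Baire category. They make no claim about the collision map, about a given table such as one made of discs, or about almost every table in a parametrized family.

\subsection{Arithmetic lengths and the critical axis}
Our construction has an analogue in Humbert's description of the critical axis of an Anosov flow \cite[Theorems 1 and 2, Corollary 3]{Hum}. There, the first resonant state is a system of leaf measures, which gives an orbit segment of length $L$ the weight $\exp(\int V-LP(V))$. A second resonance appears on the critical axis exactly when the periods are arithmetic, and it comes from multiplying the leaf measures by a function of modulus one.

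We make the periods approximately arithmetic, on subsystems of almost full pressure. The microlocal tools of \cite{Hum} do not apply to billiards, so we work with correlations and do not construct resonances. There are two ingredients.

The first is the weight of an orbit segment. We bound it from below for every ergodic equilibrium state of positive entropy. The conditional measures on leaves provide a substitute for Pesin blocks. This gives horseshoes as in Katok \cite{Kat}, without the adaptedness hypothesis of \cite{LM}. The lower bound then follows by inserting a word in typical orbits, an idea used for subshifts by Garc\'ia-Ramos and Pavlov \cite{GP}.

The second is arithmeticity. A small perturbation creates an almost tangent closed orbit with a huge Lyapunov exponent. (Tangent closed orbits were used for other purposes in \cite{TR,CDLZ}.) A short stay near this orbit decouples the past from the future, so the lengths of the excursions between two stays add up with very high accuracy. The flow then resembles the suspensions with locally constant roof of Ruelle \cite{Rue}. A second perturbation moves exponentially many excursion lengths into one arithmetic progression. Many lengths were perturbed at once, with the opposite aim, by Schenck \cite{Sch}.

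\smallskip\noindent\textbf{Outline of article.}
\begin{itemize}
\item Section \ref{sec:prelim} collects standard facts on billiards and two estimates on lengths.
\item Section \ref{sec:leaf} constructs horseshoes and proves the lower Gibbs bound.
\item Section \ref{sec:exp} produces closed orbits with large exponent.
\item Section \ref{sec:cluster} constructs the clusters.
\item Section \ref{sec:proofs} proves Theorems \ref{theo:mix} and \ref{theo:cluster} and Corollary \ref{corr}.
\end{itemize}

\section{Preliminaries}
\label{sec:prelim}
\subsection{The collision map}
Let $\nn(\theta)=(\cos\theta,\sin\theta)$, and let $\perp$ denote rotation by $\pi/2$. The boundary point with outward normal $\nn(\theta)$ and the curvature at this point are
\begin{equation}
\label{eq:support}
q(\theta)=H\nn+H'\nn^\perp,\qquad \cK(\theta)=(H+H'')^{-1}.
\end{equation}
The collision space is $M=\Theta\times[-\pi/2,\pi/2]$, where $(\theta,\varphi)$ leaves $q(\theta)$ with velocity $\nn(\theta+\varphi)$. Using $\theta$ instead of arclength only changes constants, and makes $M$ independent of the table.

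We write $T$ for the collision map and $\tau\in[\tau_{\min},\tau_{\max}]$ for the flight time. Birkhoff sums are denoted by $\tau_n=\sum_{j=0}^{n-1}\tau\circ T^j$, and likewise for other functions on $M$. Put
$$\cS_0=\{|\varphi|=\pi/2\},\qquad \cS_{\pm n}=\bigcup_{j=0}^nT^{\mp j}\cS_0.$$
The map $T^n$ is a diffeomorphism from $M\setminus\cS_n$ to $M\setminus\cS_{-n}$. An \emph{$n$-cell}, or cell of \emph{order} $n$, is one of the finitely many components of $M\setminus\cS_n$. The one containing $x$ is $Z_n(x)$.

An \emph{unstable curve} is a graph $\varphi(\theta)$ with slope in $[1,C_0]$, and a \emph{stable curve} is a graph with slope in $[-C_0,-1]$. The length of the $\theta$-projection of a curve $W$ is denoted by $|W|$. We say that $W$ \emph{extends by $\rho$} from $y\in W$ if this projection contains $[\theta(y)-\rho,\theta(y)+\rho]$. We say that $W$ \emph{$\rho$-crosses} a curve $\Sigma$ if it extends by $\rho$ from a point of $W\cap\Sigma$. When comparing coordinates, we lift $M$ to the strip $\mathbb R\times[-\pi/2,\pi/2]$.

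We use the following standard facts and their time reversals. The constants $C_0$ and $\lambda>1$ are locally uniform in the table.

\smallskip\noindent\textbf{(B1) Hyperbolicity} \cite[\S\S4.4, 4.9]{CM}. If $n\geq1$ and $W\subset M\setminus\cS_n$ is an unstable curve, so is $T^nW$. Moreover $|T^nW|\geq C_0^{-1}\lambda^n|W|$ and $|TW|\leq C_0|W|^{1/2}$.

\smallskip\noindent\textbf{(B2) Coding} \cite[Section 3]{BD}. Let $\mathcal A$ be the set of $2$-cells. Two points $x,y\notin\cS_n$, $n\geq2$, lie in the same $n$-cell if and only if $T^jx$ and $T^jy$ lie in the same element of $\mathcal A$ for $0\leq j\leq n-2$. In that case
$$\dist(T^jx,T^jy)\leq C_0\lambda^{-\min(j,n-j)},\qquad0\leq j\leq n.$$

\noindent\textbf{(B3) Singularities} \cite[\S\S4.8, 4.9]{CM}. Only countably many orbits have two tangencies. Every point of $\cS_n\setminus\cS_0$ lies on a decreasing curve in $\cS_n$ joining the two sides of the strip. Such a curve separates the strip. Hence a lifted $n$-cell which contains the lower left and upper right corners of a rectangle contains the whole rectangle. For $\cS_{-n}$ the same holds with the other two corners.

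\smallskip\noindent\textbf{(B4) Stable manifolds} \cite[\S\S4.11, 4.12]{CM}. If $x$ lies in no $\cS_n$, $n\geq0$, then $W^s(x):=\bigcap_nZ_n(x)$ is a point or a stable curve. Its nontrivial subarcs are called \emph{stable manifolds}. If $\dist(T^jx,\cS_1)\geq d\lambda^{-j}$ for all $j\geq0$, then $W^s(x)$ extends by $d/C_0$ from $x$. The sets $W^u(x)$ and the unstable manifolds are defined by time reversal.

\smallskip\noindent\textbf{(B5) Connections} \cite[\S\S7.11--7.13]{CM}, \cite[Section 5]{BD}. For every $\delta>0$ there are $\rho>0$ and $N_0$ with the following property. Let $W$ be an unstable manifold and $\Sigma$ a stable manifold with $|W|,|\Sigma|\geq\delta$, and let $N\geq N_0$. Then the image under $T^N$ of some component of $W\setminus\cS_N$ $\rho$-crosses $\Sigma$.

\smallskip
In the references, (B5) is phrased with a finite family of Cantor rectangles. The curve $\Sigma$ properly crosses one of them, so it stays away from its stable sides. By mixing of the Liouville measure, each rectangle is fully crossed by a component of $T^NW$.

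For $d>0$ put
$$M_d=\{x\mid\dist(x,\cS_1)\geq d\},\qquad\Lambda_d=\{x\mid T^jx\in M_d\text{ for all }j\in\mathbb Z\}.$$
The set $\Lambda_d$ is a compact hyperbolic set, conjugate to a subshift by (B2). Near it, $T$ is a local diffeomorphism which depends continuously on the table in the $C^1$ topology. Closing, shadowing and structural stability \cite[\S\S6.4, 18.1, 18.2]{KH} therefore apply to it.

\subsection{Invariant measures}
Invariant probability measures $\nu$ of the flow correspond to those $\mu$ of $T$ by $\nu=(\mu\times dt)/\int\tau\,d\mu$. To a potential $V$ and a number $a$ we associate the \emph{induced potential}
$$\Psi(x)=\int_0^{\tau(x)}\big(V(\Phi_tx)-a\big)\,dt.$$
Abramov's formula gives
\begin{equation}
\label{eq:abramov}
h_\mu+\int\Psi\,d\mu=\Big(h_\nu(\Phi_1)+\int V\,d\nu-a\Big)\int\tau\,d\mu.
\end{equation}
The value $\Psi(x)$ is a H\"older function of the two endpoints of the flight. By (B2), the oscillation of $\Psi_n$ on an $n$-cell is thus bounded independently of $n$.

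An ergodic measure with $h_\mu>0$ is carried by regular points. Otherwise $\mu(\cS_0)>0$, and by recurrence and (B3) the measure would have an atom.

\subsection{Lengths and deformations}
Along a trajectory, we write $q_j$, $\nn_j$, $\cK_j$, $(\theta_j,\varphi_j)$ and $t_j$ for the point, normal, curvature, coordinates and time of the $j$-th collision. The outgoing velocity $v_j$ satisfies $v_j-v_{j-1}=2\cos\varphi_j\,\nn_j$. After a change of sign at each collision, a transverse Jacobi field solves
\begin{equation}
\label{eq:jacobi}
J''=\sum_j\frac{2\cK_j}{\cos\varphi_j}J(t_j)\,\delta_{t_j},
\end{equation}
see \cite[Chapter 3]{CM}. In particular $|J|$ is convex, and the expanding multiplier of a regular closed orbit has modulus at least
\begin{equation}
\label{eq:multiplier}
\prod_j\Big(1+\frac{2\cK_j\tau_{\min}}{\cos\varphi_j}\Big).
\end{equation}
The \emph{exponent} of the orbit is the logarithm of this modulus divided by the number of collisions.

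\begin{lemm}
\label{lemm:length}
If two trajectories $q_0,\dots,q_n$ and $q_0',\dots,q_n'$ hit the same scatterers in the plane, then their lengths differ by at most $|q_0-q_0'|+|q_n-q_n'|$.
\end{lemm}
\begin{proof}
Let $\ell,\ell'$ be the lengths and $\Delta_j=q_j'-q_j$. By convexity $\nn_j\cdot\Delta_j\leq0$, so
$$\ell'-\ell\geq\sum_{j=0}^{n-1}v_j\cdot(\Delta_{j+1}-\Delta_j)\geq v_{n-1}\cdot\Delta_n-v_0\cdot\Delta_0.$$
Now exchange the two trajectories.
\end{proof}

A regular closed orbit is hyperbolic. It therefore continues along a path of tables $H+s\psi$ for as long as it stays regular. We denote $d/ds$ by a dot and extend the collisions periodically to $j\in\mathbb Z$.

\begin{lemm}
\label{lemm:response}
Put $u_j=\cos\varphi_j\,(\dot q_j\cdot\nn_j^\perp)$ and $e_j=|\psi(\theta_j)|+|\psi'(\theta_j)|$. There are $C>0$ and $\beta\in(0,1)$, locally uniform in the table and independent of the orbit, such that
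\begin{equation}
\label{eq:response}
|u_i|\leq C\sup_j\beta^{|i-j|}e_j,\qquad|\dot\theta_i|+|\dot\varphi_i|\leq\frac{C\|\psi\|_{C^1}}{\cos\varphi_i}.
\end{equation}
Moreover, the length satisfies $\dot\ell=-2\sum_j\psi(\theta_j)\cos\varphi_j$, the sum being over one period.
\end{lemm}
\begin{proof}
By \eqref{eq:support},
$$\dot q_j=\psi(\theta_j)\nn_j+\big(\psi'(\theta_j)+\dot\theta_j/\cK_j\big)\nn_j^\perp.$$
Since $\dot\ell=\sum_j(v_{j-1}-v_j)\cdot\dot q_j$, the last claim follows.

Let $\alpha_j=\theta_j+\varphi_j$ be the angle of $v_j$, and let $\ell_j=|q_{j+1}-q_j|$. Then
$$\ell_j\dot\alpha_j=(\dot q_{j+1}-\dot q_j)\cdot v_j^\perp=-u_j-u_{j+1}+O(e_j+e_{j+1}).$$
The reflection law gives $\dot\alpha_{j-1}+\dot\alpha_j=2\dot\theta_j=2\cK_j(u_j/\cos\varphi_j-\psi'(\theta_j))$. Hence
$$\frac{u_{j-1}+u_j}{\ell_{j-1}}+\frac{u_j+u_{j+1}}{\ell_j}+\frac{2\cK_j}{\cos\varphi_j}u_j=O(e_{j-1}+e_j+e_{j+1}).$$
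With $\beta^2=(1+\tau_{\min}\min\cK)^{-1}$, we obtain
$$|u_j|\leq\beta^2\max(|u_{j-1}|,|u_{j+1}|)+C(e_{j-1}+e_j+e_{j+1}).$$
Multiply by $\beta^{|i-j|}$ and take the supremum over $j$, which is finite by periodicity. This gives the first estimate in \eqref{eq:response}. The second follows from the formulas for $\dot\theta_j$ and $\dot\alpha_j$.
\end{proof}

\section{Leaf measures and a lower Gibbs bound}
\label{sec:leaf}
In this section the table is fixed and arbitrary.

\subsection{Tame families of cells}
\begin{defi}
An $n$-cell $Z$ is \emph{$(\delta,\rho)$-good} if there are a stable manifold $\Sigma$ with $|\Sigma|\geq\delta$ and a compact set $Z'\subset Z$ such that every unstable manifold which $\rho$-crosses $\Sigma$ contains an arc $W'\subset Z'$ with $|T^nW'|\geq\delta$.

A family of cells is \emph{tame} if there is $\delta>0$ such that, for every $\rho>0$, all its cells of large enough order are $(\delta,\rho)$-good.

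An $n$-cell is \emph{$d$-safe} if it contains a point $x$ such that
$$\dist(T^jx,\cS_1)\geq d\lambda^{-\min(j,|n-j|)}\quad\text{for all }j\geq0.$$
\end{defi}
One may always decrease $\delta$, so a union of two tame families is tame.

\begin{lemm}
\label{lemm:safe}
For every $d>0$, the family of $d$-safe cells is tame.
\end{lemm}
\begin{proof}
Let $x$ be as in the definition, and let $\delta$ be a small multiple of $d$. By (B4), $x$ lies on a stable manifold $\Sigma$ with $|\Sigma|=\delta$. Suppose that $W$ $\rho$-crosses $\Sigma$ at $y$. Consider an arc $W'\subset W\setminus\cS_n$ starting at $y$, with $|T^nW'|\leq\delta$. By (B1), for $0\leq j\leq n$ every point of $T^jW'$ is within
$$C\delta(\lambda^{-j}+\lambda^{-(n-j)})\leq\tfrac d2\lambda^{-\min(j,n-j)}$$
of $T^jx$. So $W'$ lies in a compact subset of $Z_n(x)$ which does not depend on $W$. Also $|W'|\leq C_0\lambda^{-n}\delta<\rho$ for large $n$. We can therefore lengthen $W'$ until $|T^nW'|=\delta$.
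\end{proof}

Typical orbits of an invariant measure may approach $\cS_1$ too fast to be safe. The next proposition uses leaf measures in place of any control on this approach.

\begin{prop}
\label{prop:block}
Let $\mu$ be ergodic with $h_\mu>0$. There is a set $G$ of regular points with $\mu(G)\geq3/4$ such that the family $\{Z_n(x)\mid n\geq1,\ x\in G\cap T^{-n}G\}$ is tame.
\end{prop}
\begin{proof}
\textbf{The leaf measures have no atoms.} Let $\xi$ be the partition into the sets $W^s(x)$, and let $\mu^s_x$ be its conditional measures. By (B2), $\mathcal A$ is a finite generator and $\xi=\bigvee_{j\geq0}T^{-j}\mathcal A$. The partitions $T^n\xi$ increase. The ergodic theorem, applied to the information function, gives almost everywhere
$$-\tfrac1n\log\mu_x^s\big((T^n\xi)(x)\big)\longrightarrow H_\mu(T\xi\mid\xi)=h_\mu>0.$$
So $\mu_x^s$ has no atoms for almost every $x$. The same holds on unstable leaves. In particular, almost every $x$ is an interior point of the arc $W^u(x)$.

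\textbf{Choice of $G$.} Let $E$ be the set of $x$ such that $W^u(x)$ extends by $\delta$ from $x$. Let $G_1$ be the set of $x$ such that every arc $\Sigma\subset W^s(x)$ with $|\Sigma|\leq\delta$ has $\mu^s_x(\Sigma)\leq1/2$. Fix $\delta$ so small that $\mu(E)\geq15/16$ and $\mu(G_1)\geq7/8$. By Doob's maximal inequality, the set
$$G_2=\{y\mid\mu(E\mid T^n\xi)(y)>1/2\text{ for all }n\geq0\}$$
has measure at least $7/8$. Let $G$ be $G_1\cap G_2$, with a suitable invariant null set removed.

If $x\in G\cap T^{-n}G$, then $\mu_x^s(T^{-n}E)=\mu(E\mid T^n\xi)(T^nx)>1/2$. Since $x\in G_1$, there is an arc $\Sigma\subset W^s(x)$ with $|\Sigma|\geq\delta$ whose endpoints $x^\pm$ satisfy $T^nx^\pm\in E$.

\textbf{The cell $Z_n(x)$ is good.} For large $n$ we have $|T^n\Sigma|\leq\delta$. The two curves $W^u(T^nx^\pm)$ then contain graphs over a common compact interval $I$, which contains the projection of $T^n\Sigma$ and has length between $\delta$ and $2\delta$. Let $R$ be the compact region between these graphs. It contains $T^n\Sigma$.

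The union of the two graphs and $T^n\Sigma$ is connected and misses $\cS_{-n}$. Applying (B3) to vertical segments, we see that $R$ misses $\cS_{-n}$. Thus $Z'=T^{-n}R$ is a compact subset of $Z_n(x)$.

Let an unstable manifold $W$ $\rho$-cross $\Sigma$ at $y$, and let $W''$ be the component of $y$ in $W\setminus\cS_n$. Distinct sets $W^u(\cdot)$ are disjoint, so $T^nW''$ cannot cross the two graphs. Its part over $I$ therefore lies in $R$. The preimage $W'$ of this part lies in $Z'$, and $|W'|\leq2\delta C_0\lambda^{-n}<\rho$ for large $n$. So $W'$ reaches neither end of $W''$, and $T^nW'$ is a graph over the whole of $I$.
\end{proof}

\subsection{Chains and horseshoes}
Fix a tame family and an integer $N$. A \emph{chain} is a sequence $(Z^1,\dots,Z^j)$ of cells of the family, with orders $n_i\geq N$. Its order is $\sum_i(n_i+N)$. A point \emph{follows} the chain if, for each $i$, its orbit lies in $Z^i$ at time $\sum_{i'<i}(n_{i'}+N)$.

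\begin{lemm}
\label{lemm:spec}
For every tame family one can choose $N$ with the following property. For every finite subfamily there is $d>0$ such that each chain of cells of the subfamily is followed by a point of $\Lambda_d$.
\end{lemm}
\begin{proof}
Let $\delta$ be a small tameness constant, and let $2\rho$ and $N_0$ be given by (B5). Choose $N\geq\max(N_0,2)$ such that the cells of order at least $N$ are $(\delta,\rho)$-good.

We first check that connections can be kept away from the singularities. Let $W_1$ be the component given by (B5), and let $W_2\subset W_1$ be the arc whose image extends by exactly $\rho$ from the crossing point. By the last inequality in (B1), $W_1$ extends by some $\rho'(\rho,N)>0$ from each point of $W_2$. By the rectangle property in (B3), $W_2$ lies in a compact subset of $M\setminus\cS_N$ which depends only on $\rho$ and $N$.

Start from an unstable manifold $W$ with $|W|\geq\delta$, and alternate between such a connection and the defining property of a good cell. The resulting nested arcs contain a point which follows the chain. Along the chain its orbit stays in $M_d$, where $d$ depends only on the finite subfamily. Finally, prolong the chain on both sides and pass to a limit to get a point of $\Lambda_d$.
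\end{proof}

From now on, chains are formed with this $N$.

\begin{lemm}
\label{lemm:count}
Let $\Psi$ be an induced potential. Consider chains of the same order $n$, indexed by a nonempty finite set $\mathcal D$. Suppose that each regular point follows them for at most $R$ indices, and that $\Psi_n\geq s$ at every regular point which follows one of them. Then some $\Lambda_d$ carries an ergodic measure $\mu'$ with
$$h_{\mu'}+\int\Psi\,d\mu'\geq\frac1n\Big(\log\frac{\#\mathcal D}R+s\Big).$$
\end{lemm}
\begin{proof}
By Lemma \ref{lemm:spec}, each of the $(\#\mathcal D)^j$ concatenations of $j$ chains is followed by a point of $\Lambda_d$, with $d$ independent of $j$. The concatenations which a point follows are determined by its $jn$-cell, and there are at most $R^j$ of them. So at least $(\#\mathcal D/R)^j$ cells of order $jn$ contain a point of $\Lambda_d$ where $\Psi_{jn}\geq js$. This bounds the pressure of $\Psi$ on the subshift $\Lambda_d$ from below. Take for $\mu'$ an ergodic equilibrium state of this subshift.
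\end{proof}

\begin{prop}
\label{prop:horseshoe}
Let $\mu$ be ergodic with $h_\mu>0$, and let $\Psi$ be an induced potential with $h_\mu+\int\Psi\,d\mu>0$. Then some $\Lambda_d$ carries an ergodic measure $\mu'$ with $h_{\mu'}+\int\Psi\,d\mu'>0$.

Moreover, regular periodic points are dense in $M$.
\end{prop}
\begin{proof}
Let $G$ be given by Proposition \ref{prop:block}, so that $\mu(G\cap T^{-n}G)\geq1/2$. By the Birkhoff and Shannon--McMillan--Breiman theorems, there are sets $\mathcal X_n\subset G\cap T^{-n}G$ of points lying in distinct $n$-cells such that
\begin{equation}
\label{eq:typical}
\log\#\mathcal X_n\geq nh_\mu-o(n),\qquad\min_{\mathcal X_n}\Psi_n\geq n\int\Psi\,d\mu-o(n).
\end{equation}
Apply Lemma \ref{lemm:count}, with $R=1$ and $n$ large, to the chains made of one cell $Z_n(x)$, $x\in\mathcal X_n$. This proves the first claim.

The second claim is classical, and can be seen as follows. Take for $\mu$ the Liouville measure, which is ergodic with positive entropy and full support. Given a ball, ergodicity and (B2) provide $x\in G\cap T^{-n}G$ and $j<n$, with $n$ large, such that $T^jZ_n(x)$ lies in the concentric ball of half the radius. All the chains $(Z_n(x),\dots,Z_n(x))$ are followed by points of one set $\Lambda_d$. When the chain is long, two of the visits to the smaller ball are very close, and the closing lemma applies.
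\end{proof}

\subsection{The lower Gibbs bound}
\begin{prop}
\label{prop:gibbs}
Let $\mu$ correspond to an ergodic equilibrium state of $V$ with positive entropy, and let $\Psi$ be induced by $V$ and $a=P(V)$. For every $d>0$ there are $c>0$ and $N$ such that every $d$-safe cell $U$ of order $m\geq N$ satisfies
$$\mu(U)\geq c\,\exp\big(\sup\nolimits_U\Psi_m\big).$$
\end{prop}
\begin{proof}
Apply Lemma \ref{lemm:spec} to the union of the families in Lemma \ref{lemm:safe} and Proposition \ref{prop:block}. This fixes $N$. Below, $C$ depends only on $N$, $\Psi$ and the table.

\textbf{Inserting $U$ in typical orbits.} Fix $0<p<1/(3N)$, let $n$ be large and put $j=\lfloor pn\rfloor$. Choose $\mathcal X_n$ as in \eqref{eq:typical}. We may also require that, before time $n$, each $x\in\mathcal X_n$ visits $G$ at least $n/2$ times and $U$ at most $(\mu(U)+p)n$ times.

For each $x\in\mathcal X_n$, mark at least $n/(3N)$ times of visit to $G$ which lie in $[N,n-N]$ and are at least $N$ apart. Any choice of $j$ marked times cuts the orbit segment into $j+1$ pieces. Their cells $Z^0,\dots,Z^j$ belong to the tame family, and we form the chain
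$$(Z^0,U,Z^1,U,\dots,U,Z^j),\quad\text{of order }n'=n+jm+(2j+1)N.$$
Let $\mathcal D$ be the set of all choices of $x$ and of $j$ marked times. Then
$$\#\mathcal D\geq\#\mathcal X_n\Big(\frac n{3Nj}\Big)^j.$$
Birkhoff sums have bounded oscillation on cells. So at a point following one of these chains,
$$\Psi_{n'}\geq s:=n\int\Psi\,d\mu-o(n)+j\big(\sup\nolimits_U\Psi_m-C\big).$$

\textbf{The multiplicity.} Let $y$ follow the chain of some element of $\mathcal D$, built from $x$. Consider a visit of $y$ to $U$ at a time $i<n'$. If $[i,i+m]$ lies within the time span of one of the cells $Z^0,\dots,Z^j$, then the visit corresponds to a visit of $x$ to $U$. At most $(2j+1)(m+N)$ times $i$ are not of this kind. Thus $y$ has at most $p'n$ such visits, where
$$p'=\mu(U)+4p(m+N).$$

Suppose we know which $j$ of these visits are the inserted copies of $U$. Then we know the cut times and the cells $Z^0,\dots,Z^j$. By (B2), these determine $Z_n(x)$, and hence $x$, once one element of $\mathcal A$ is specified at each cut. We may therefore take
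$$R=\Big(\frac{e\,p'n\,\#\mathcal A}j\Big)^j\geq\binom{\lfloor p'n\rfloor}j(\#\mathcal A)^j.$$

\textbf{Conclusion.} By \eqref{eq:abramov}, $h_{\mu'}+\int\Psi\,d\mu'\leq0$ for every invariant $\mu'$, with equality for $\mu$. Lemma \ref{lemm:count} gives
$$0\geq\log\frac{\#\mathcal D}R+s\geq j\big(\sup\nolimits_U\Psi_m-C-\log p'\big)-o(n).$$
Divide by $j$, let $n\to\infty$, and then let $p\to0$.
\end{proof}

\section{Closed orbits with large exponent}
\label{sec:exp}
\begin{prop}
\label{prop:exp}
For every $\chi>0$, every nonempty open set $\cU\subset\mathcal T^r$ contains a table with a regular closed orbit of exponent larger than $\chi$.
\end{prop}
\begin{proof}
Start from a smooth table $H\in\cU$. We will push a scatterer towards a closed orbit which nearly touches it.

\textbf{A tangent orbit which does not return to its point of tangency.} For $p\in\Theta$, consider the orbit tangent to the boundary at $q(p)$, with velocity $\nn^\perp(p)$. By (B3), it has no other tangency unless $p$ lies in a countable set. Number its other collisions $\theta_j(p)$, $j\in\mathbb Z$, so that the tangency occurs at time $0$, between collisions $0$ and $1$.

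Varying $p$ gives the Jacobi field with $J(0)=0$ and $J'(0)=1$. Where no other tangency occurs up to the $j$-th collision, we thus have
\begin{equation}
\label{eq:thetaprime}
|\theta_j'(p)|=\cK_j|J(t_j)|/\cos\varphi_j.
\end{equation}
By \eqref{eq:jacobi}, $|J(t)|\geq|t|$, and $|J(t)|$ is nondecreasing in each curvature. So there is $j_0$, uniform near $H$, such that $|\theta_j'|\geq2$ for $|j|>j_0$.

Fix $p_0$ outside the countable set. Add to $H$ a small smooth function which equals a negative multiple of $(\theta-p_0)^2$ near $p_0$, and vanishes near those $\theta_j(p_0)$, $|j|\leq j_0$, which differ from $p_0$. The orbit segment $|j|\leq j_0$ is unchanged, while $\cK(p_0)$ increases. If $|j|\leq j_0$ and $\theta_j(p_0)=p_0$, this strictly increases \eqref{eq:thetaprime}. We can therefore arrange that $|\theta_j'(p_0)|\neq1$ for all such $j$.

For the new table, still called $H$, each equation $\theta_j(p)=p$ has only isolated solutions in a fixed neighborhood of $p_0$, apart from the countable exceptional set. Hence we can fix $p$ whose orbit has no other tangency and satisfies $\theta_j(p)\neq p$ for all $j$. We call it the reference orbit.

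\textbf{A closed orbit which must degenerate.} Let $C,\beta$ be as in Lemma \ref{lemm:response}, and choose in turn:
\begin{itemize}
\item $n_1\geq1$ with $C\beta^{n_1}\leq1/2$;
\item a small $w>0$ such that $[p-2w,p+2w]$ contains no $\theta_j(p)$ with $|j|\leq n_1$;
\item $n_2\geq n_1$ with $C\beta^{n_2}(1+4/w)\leq1/2$.
\end{itemize}
Take a smooth $\psi:\Theta\to[0,1]$, supported in $[p-w,p+w]$ and equal to $1$ near $p$, with $|\psi'|\leq4/w$. We also require $\psi$ to be constant near each of the finitely many points $\theta_j(p)$, $|j|\leq n_2$.

Consider a regular closed orbit of $H+s\psi$ whose collisions $|j|\leq n_2$ are close to those of the reference orbit. Then $e_j=0$ for $|j|\leq n_1$, $e_j\leq1$ for $|j|\leq n_2$, and $e_j\leq1+4/w$ for all $j$. Lemma \ref{lemm:response} gives $|u_0|,|u_1|\leq1/2$. So the side $[q_0,q_1]$ moves with transverse speed at most $1/2$, while the scatterer near $q(p)$ advances with unit speed. The distance $c(s)$ between them satisfies $\dot c\leq-1/2$.

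By the second estimate in \eqref{eq:response}, there is $s_0>0$ such that every closed orbit which starts close enough to the reference orbit remains close to it for $0\leq s\leq s_0$, as long as it is regular. We may assume that $H+s\psi\in\cU$ for these $s$. By Proposition \ref{prop:horseshoe}, there is such an orbit with $0<c(0)<s_0/2$. Its maximal regular continuation $\gamma_s$ is therefore defined on an interval $[0,s_*)$ with $s_*<s_0$.

Let $s\to s_*$ along a sequence for which $\gamma_s$ converges. If some $\cos\varphi_j$ tends to zero, we are done by \eqref{eq:multiplier}. Otherwise the limit is a polygon with transverse reflections. It is not regular, so its sides touch scatterers at finitely many interior points.

\textbf{Adding an almost tangent reflection.} To each of these tangencies corresponds a small positive distance between a side of $\gamma_s$ and a scatterer. Let $c$ be the least of these distances. After passing to a subsequence, it always comes from the same tangency, with a scatterer $B$. Take Cartesian coordinates $(X,Y)$ in which the side is $\{Y=0\}$ and the nearest point of $B$ is $(0,c)$.

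For $q$ near the origin, let $\gamma^q$ be the loop based at $q$ which is close to $\gamma_s$ and reflects at the same scatterers, ignoring the tangencies. It exists and is smooth in $(q,s)$, up to $s=s_*$, because no nonzero Jacobi field vanishes twice. Its length $F(q)$ has gradient $v^--v^+$, where $v^-$ and $v^+$ are the incoming and outgoing velocities at $q$.

On $\{Y=0\}$ the loop is $\gamma_s$, so $\nabla F=0$ there. Differentiating in $Y$ at the origin gives a Jacobi field $J$ with $|J|=1$ at both ends, and
$$\partial_Y^2F(0)=\int J'^2+\sum_j\frac{2\cK_j}{\cos\varphi_j}J(t_j)^2>0.$$
Thus $F=F(0)+Y^2g$, where $g$ is smooth and bounded below by a positive constant on a fixed small disc.

It follows that the minimum of $F$ on the part of $B$ in this disc is attained at a point $q=o(1)$ with $Y=(1+o(1))c$. At this point $\nabla F$ is nonzero and of size $O(c)$. So $q\in\partial B$, and $v^+-v^-$ is a positive multiple of the outward normal. This is the reflection law, with $0<\cos\varphi=O(c)$.

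It remains to see that the other tangencies do not block $\gamma^q$. The function $|J|$ is convex, equals $1$ at both ends, and is not constant by \eqref{eq:jacobi}. So $|J(t)|<1$ at every interior time, also for the limit polygon. At another tangency, occurring at time $t$, the distance to the scatterer was at least $c$, and it changes by at most $(|J(t)|+o(1))c$. It therefore stays positive.

Hence $\gamma^q$ is a regular closed orbit of $H+s\psi$, with one more collision than $\gamma_s$. Its exponent tends to infinity by \eqref{eq:multiplier}.
\end{proof}

\section{Clusters in the length spectrum}
\label{sec:cluster}
Fix a potential $V$ and a number $a$. For each table, $\Psi$ denotes the corresponding induced potential.

\begin{defi}
Let $A\geq1$ and $d>0$. An \emph{$(A,d)$-cluster of length $L$} consists of integers $n\geq2k\geq2$, a point $z\in M$ with $\cos\varphi(z)\geq1/L$, and a finite set $\mathcal C$ of regular fixed points of $T^n$, such that:
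\begin{itemize}
\item[(C1)] $\sum_{x\in\mathcal C}e^{\Psi_n(x)}\geq e^{2k\|\Psi\|_\infty}$.
\item[(C2)] For $x\in\mathcal C$, the cell $Z_{n+2k}(T^{-k}x)$ is $d$-safe.
\item[(C3)] For $x\in\mathcal C$ and $y\in[x]:=T^kZ_{n+2k}(T^{-k}x)$, the numbers $\dist(y,z)$, $\dist(T^ny,z)$ and $|\tau_n(y)-L|$ are at most $e^{-AL}$.
\end{itemize}
\end{defi}
By (B2), the sets $[x]$, $x\in\mathcal C$, are pairwise disjoint.

\begin{prop}
\label{prop:cluster}
Suppose that the table $H_0$ has an ergodic flow-invariant measure $\nu$ with positive entropy such that $h_\nu(\Phi_1)+\int V\,d\nu>a$. Then there are $d>0$ and an open neighborhood $\cU_0$ of $H_0$ with the following property. For all $A\geq1$ and $L_0>0$, every table in some dense open subset of $\cU_0$ has an $(A,d)$-cluster of length at least $L_0$.

If $V=0$ and $a>0$, the points of the cluster can be taken of least period $n$.
\end{prop}
\begin{proof}
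\textbf{Choice of the constants.} By \eqref{eq:abramov}, Proposition \ref{prop:horseshoe} and structural stability, there are $\sigma\in(0,1/2)$, $d>0$, $C_1\geq1$ and $\cU_0$ such that every table in $\cU_0$ has an ergodic measure $\mu$, with support $K\subset\Lambda_{3d}$, satisfying
\begin{equation}
\label{eq:gap}
h_\mu+\int\Psi\,d\mu>8\sigma.
\end{equation}
We also arrange that $\tau$ and $|\Psi|$ are at most $C_1$, and that $\|DT\|\leq e^{C_1}$ on the $d$-neighborhood of $K$.

Fix $A$, $L_0$ and a nonempty open set $\cU\subset\cU_0$. We must find a nonempty open subset of $\cU$ whose tables have a cluster. If $r=\infty$, we shrink $\cU$ to the set of smooth tables in a $C^{r'}$-ball, with $3\leq r'<\infty$, and write $r$ for $r'$ below. Choose an even integer $b$ with
\begin{equation}
\label{eq:b}
b\sigma\geq2C_1(r+1),\qquad\text{and put }\chi=6AbC_1^2/\sigma.
\end{equation}
By Proposition \ref{prop:exp}, some $H_1\in\cU$ has a regular periodic point $z$ of exponent larger than $2\chi$. From now on, $\mu$ and $K$ are those of $H_1$.

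\textbf{A hyperbolic set.} By (B4) and (B5), the table $H_1$ has regular heteroclinic orbits from the orbit of $z$ to $K$ and back. Together with $K$ and the orbit of $z$, they form a compact invariant set $\Lambda$ of regular points, which is hyperbolic.

Take a small $\epsilon_1<d/2$. By the shadowing theorem, there are $\epsilon_2>0$ and a $C^3$-neighborhood $\cU_1$ of $H_1$ in $\cU$ such that, for each $H\in\cU_1$, every periodic $\epsilon_2$-pseudo-orbit of $H_1$ in $\Lambda$ is $\epsilon_1$-shadowed by a unique periodic orbit of $H$. Taking $\epsilon_1$ and $\cU_1$ small, we also have the following, uniformly for $H\in\cU_1$.
\begin{itemize}
\item[(i)] The $3\epsilon_1$-neighborhood of $\Lambda$ is at positive distance from $\cS_2$, and the $\epsilon_1$-neighborhood of $K$ lies in $M_d$.
\item[(ii)] If $x\in K$ and $\dist(x,y)\leq\epsilon_1$, then $\Psi(y)$ for $H$ and $\Psi(x)$ for $H_1$ differ by at most $\sigma$.
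\item[(iii)] Let $z_H$ be the continuation of $z$. If the orbit of $y$ is $2\epsilon_1$-close to that of $z$ during $[-i,0]$, then $y$ is within $Ce^{-\chi i}$ of the local unstable manifold of $z_H$. If this holds during $[-i,i]$, then $\dist(y,z_H)\leq Ce^{-\chi i}$.
\end{itemize}
Property (iii) is the usual estimate near a saddle. Here the two multipliers are reciprocal, because $T$ preserves an area. In the rest of the proof, $m$ is a large integer and the constants $C$ do not depend on it.

\textbf{Loops.} Fix $x_*\in K$, and fix $(\epsilon_2/2)$-pseudo-orbits in $\Lambda$ from $z$ to $x_*$ and from $x_*$ to $z$. They exist because $\mu$ is ergodic with support $K$. Let $O$ be the ball of radius $\epsilon_2/2$ about $x_*$.

Since $\limsup_m\mu(O\cap T^{-m}O)>0$, the argument for \eqref{eq:typical} gives the following for infinitely many $m$. There is a set $\cW\subset K\cap O\cap T^{-m}O$ of points in distinct $m$-cells, with
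$$\#\cW\geq e^{m(h_\mu-\sigma)},\qquad\min_{\cW}\Psi_m\geq m\Big(\int\Psi\,d\mu-\sigma\Big).$$
By (i) and (B2), the set $\cW$ is $(m,3\epsilon_1)$-separated.

Let $g$ be the largest multiple of the period of $z$ not exceeding $\sigma m/(2C_1)$. Put
$$\alpha=e^{-2C_1m},\qquad\omega=\alpha^{r+1},\qquad\zeta=e^{-3AbC_1m},$$
so that $e^{-\chi g}\leq C\zeta$.

The \emph{loop} of $w\in\cW$ is the following pseudo-orbit. It runs along the orbit of $z$ for $g$ steps, goes to $x_*$, follows $w$ for $m$ steps, returns to $z$, and runs along the orbit of $z$ for $g$ more steps. All loops have the same number $m'=m+2g+O(1)\leq2m$ of steps. By (ii), any orbit segment of a table in $\cU_1$ which $\epsilon_1$-shadows a loop satisfies
\begin{equation}
\label{eq:weight}
\Psi_{m'}\geq m\Big(\int\Psi\,d\mu-4\sigma\Big).
\end{equation}
Let $\gamma_w$ be the closed orbit which shadows the periodic repetition of the loop, and let $\ell_w$ be its length over $m'$ collisions. Both depend on $H\in\cU_1$.

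\textbf{Each orbit gets its own piece of boundary.} In this step the table is $H_1$. Let $y_w$ be the point of $\gamma_w$ at step $g$, and let $\theta_w=\theta(y_w)$.

For $w\neq w'$, the orbits of $y_w$ and $y_{w'}$ become $\epsilon_1$-separated after a bounded number of steps followed by at most $m$ steps near $K$. Hence $\dist(y_w,y_{w'})\geq C^{-1}e^{-C_1m}$. By (iii), both points are within $C\zeta$ of one Lipschitz graph over $\theta$. Therefore $|\theta_w-\theta_{w'}|>8\alpha$ for large $m$.

Join $w$ to $w'\neq w$ by an edge if $\gamma_w$ has a collision whose $\theta$-coordinate is within $4\alpha$ of $\theta_{w'}$. Each collision creates at most one edge, so there are at most $m'\#\cW$ edges. By Tur\'an's theorem, there is an independent set $\cW'$ with
\begin{equation}
\label{eq:turan}
\#\cW'\geq\frac{\#\cW}{2m'+1}\geq e^{m(h_\mu-2\sigma)}.
\end{equation}

\textbf{Making the lengths arithmetic.} For $w\in\cW'$, let $\psi_w\geq0$ be a bump function equal to $1$ within distance $\alpha$ of $\theta_w$ and supported within distance $2\alpha$, with $\|\psi_w\|_{C^i}\leq C\alpha^{-i}$ for $i\leq r$. The supports are disjoint. Let $c_0>0$ be a lower bound for $\cos\varphi$ near $z$, and consider the tables
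$$H_1+\sum_{w\in\cW'}s_w\psi_w,\qquad0\leq s_w\leq\omega/c_0.$$
The perturbation has $C^r$ norm $O(\alpha)$, so these tables lie in $\cU_1$ for large $m$. Its $C^1$ norm is $O(\alpha^r)$, so by \eqref{eq:response} all collisions of all the $\gamma_w$ move by $o(\alpha)$.

Thus, for all these tables and all $w\in\cW'$, the orbit $\gamma_w$ hits the set $\{\psi_w=1\}$ and misses the supports of the other bumps. By Lemma \ref{lemm:response},
$$\frac{\partial\ell_w}{\partial s_w}\leq-2c_0,\qquad\frac{\partial\ell_w}{\partial s_{w'}}=0\quad(w'\neq w).$$
Further visits of $\gamma_w$ to its own bump contribute with the same sign. By the intermediate value theorem, we can choose the $s_w$ so that every $\ell_w$ lies in $\omega\mathbb Z$. Hence the open set
$$\cU_2=\{H\in\cU_1\mid\dist(\ell_w,\omega\mathbb Z)<\zeta\text{ for all }w\in\cW'\}$$
is nonempty. We show that each $H\in\cU_2$ has a cluster.

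\textbf{Concatenating loops.} Put $n=bm'$ and $k=\lfloor m'/2\rfloor$. Each tuple $(w_1,\dots,w_b)\in(\cW')^b$ gives a fixed point $x$ of $T^n$ which shadows the concatenation of the $b$ loops. Distinct tuples give distinct points.

By (iii), the points $T^{im'}x$ and the initial points of the $\gamma_w$ are all within $C\zeta$ of $z_H$. Applying Lemma \ref{lemm:length} to each loop, we obtain
$$\Big|\tau_n(x)-\sum_{i=1}^b\ell_{w_i}\Big|\leq C\zeta,\qquad\text{so}\quad\dist(\tau_n(x),\omega\mathbb Z)\leq C\zeta.$$

If $V=0$ and $a>0$, we now discard the points of least period smaller than $n$. By (i) and (B2), such a point is determined by its least period and by $w_1,\dots,w_{b/2}$. So there are at most $n(\#\cW')^{b/2}$ of them. In this case $h_\mu>8\sigma$ by \eqref{eq:gap}, and \eqref{eq:turan} shows that we discard less than half of the points.

Since $\tau_n\leq2bC_1m$, only $O(m/\omega)$ multiples of $\omega$ can occur. By the pigeonhole principle, there are $L\in\omega\mathbb Z$ and a set $\mathcal C$ of our points such that
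$$\#\mathcal C\geq\frac{\omega(\#\cW')^b}{Cm},\qquad|\tau_n(x)-L|\leq C\zeta\quad(x\in\mathcal C).$$
For large $m$ we have $L\geq L_0$, $\cos\varphi(z_H)\geq1/L$ and $L\leq2bC_1m+1$. In particular, $\zeta=o(e^{-AL})$.

\textbf{Verification of (C1)--(C3).} By \eqref{eq:gap}, \eqref{eq:weight}, \eqref{eq:turan} and \eqref{eq:b},
$$\sum_{x\in\mathcal C}e^{\Psi_n(x)}\geq\frac{\omega\,e^{2b\sigma m}}{Cm}\geq\frac{e^{b\sigma m}}{Cm}\geq e^{2C_1m}\geq e^{2k\|\Psi\|_\infty}.$$
This is (C1).

The times $-k$ and $n+k$ are within $O(1)$ of the middle of a passage near $K$. By (i), the orbit of $x$ lies in $M_d$ for $m/3$ steps on each side of these times. At all other times, its distance to $\cS_1$ is bounded below independently of $m$, so it exceeds $d\lambda^{-m/3}$. This is (C2).

Let $y\in[x]$. Since $k\geq g+m/3$, (B2) gives $\dist(T^jy,T^jx)\leq\epsilon_1$ for $-g\leq j\leq n+g$. By (iii), both $y$ and $T^ny$ are within $C\zeta$ of $z_H$. Lemma \ref{lemm:length} then gives $|\tau_n(y)-\tau_n(x)|\leq C\zeta$. This is (C3), with base point $z_H$.
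\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{theo:mix}]
Fix a countable basis of $\mathcal T^r$ and a countable set $\mathcal V$ of potentials which is dense in $C^0(\mathbb T^2\times\mathbb S^1)$.

\textbf{A countable decomposition.} Suppose that the table $H$ has an exponentially mixing equilibrium state $\nu$ of positive entropy, for some potential $V'$. Then $\nu$ is ergodic. Let $\mu$ be the corresponding measure on $M$. We attach to $H$ the following data.
\begin{itemize}
\item An integer $l$ as in \eqref{eq:mix}. We put $\epsilon=1/(20l(l+1))$.
\item A potential $V\in\mathcal V$ and a rational $a$ with $\|V-V'\|_\infty\leq\epsilon$ and $a+\epsilon<P(V')<a+2\epsilon$. Then $h_\nu(\Phi_1)+\int V\,d\nu>a$.
\item A rational $d>0$ and a basic open set $\cU_0\ni H$ as in Proposition \ref{prop:cluster}. We take $\cU_0$ so small that the curvatures, the flight times and the distances between scatterers have uniform positive bounds on it.
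\item A rational $c>0$ and an integer $N$ as in Proposition \ref{prop:gibbs}, for $V'$, $\mu$ and $d$.
\end{itemize}
There are countably many possible data. We claim that a table with given data has no $(1,d)$-cluster of length $L\geq L_0$ for $(V,a)$, where $L_0$ depends only on the data. By Proposition \ref{prop:cluster}, the set of tables with given data is then nowhere dense, and the theorem follows.

Consider such a cluster, with $L$ large. Below, $C$ depends only on the data.

\textbf{The cluster has large measure.} Let $\Psi'$ be induced by $V'$ and $P(V')$. Then $\Psi'\geq\Psi-3\epsilon\tau$. For $x\in\mathcal C$ we have $\tau_{n+2k}(T^{-k}x)\leq2\tau_n(x)\leq3L$, and hence
$$\Psi'_{n+2k}(T^{-k}x)\geq\Psi_n(x)-2k\|\Psi\|_\infty-9\epsilon L.$$
Also $n\geq N$ when $L$ is large. Let $Y$ be the disjoint union of the sets $[x]$, $x\in\mathcal C$. By (C2), Proposition \ref{prop:gibbs} and (C1),
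\begin{equation}
\label{eq:mass}
\mu(Y)\geq c\,e^{-9\epsilon L}.
\end{equation}

\textbf{A test function.} Let $t_0$ be half the least distance between two scatterers in the plane. Put $z'=\Phi_{t_0}z$ and $\eta=e^{-10\epsilon L}$, and note that $e^{-L}=o(\eta)$. Since $\cos\varphi(z)\geq1/L$, the base point of $z'$ is at distance at least $1/(CL)$ from the scatterers.

Let $F:\mathbb T^2\times\mathbb S^1\to[0,1]$ be smooth, equal to $1$ on the ball $B(z',2\eta)$ and supported in $B(z',3\eta)$, with $\|F\|_{C^l}\leq C\eta^{-l}$. A free flight spends a time $O(\eta)$ in the support, so $\int F\,d\nu\leq C\eta$.

Let $y\in Y$ and $|t-t_0|\leq\eta$. By (C3), both $\Phi_ty$ and
$$\Phi_L(\Phi_ty)=\Phi_{t+L-\tau_n(y)}(T^ny)$$
lie in $B(z',2\eta)$. With \eqref{eq:mass}, this gives
$$\int F\,(F\circ\Phi_L)\,d\nu\geq\frac{2\eta\,\mu(Y)}{\tau_{\max}}\geq C^{-1}e^{-19\epsilon L}.$$
On the other hand, \eqref{eq:mix} and the choice of $\epsilon$ give
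$$\int F\,(F\circ\Phi_L)\,d\nu\leq C\eta^2+C\eta^{-2l}e^{-L/l}\leq Ce^{-20\epsilon L}.$$
So $L$ is bounded in terms of the data, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cluster}]
Take $V=0$. Let $i\geq1$ be an integer and $a>0$ a rational number. Let $\mathcal E_{i,a}$ be the set of tables with $a<h<a+1/(2i)$ such that, for every $L\geq i$, fewer than $e^{(h-1/i)L}$ primitive regular closed orbits have length within $e^{-iL}$ of $L$. Every table for which the theorem fails belongs to one of these countably many sets.

By the variational principle, Proposition \ref{prop:cluster} applies at each $H_0\in\mathcal E_{i,a}$. For an $(i,d)$-cluster, $\Psi=-a\tau$, so (C1) and (C3) give $\#\mathcal C\geq e^{a(L-1)}$. The points of $\mathcal C$ have least period $n\leq(L+1)/\tau_{\min}$. When $L_0\geq i$ is large, they therefore lie on at least $e^{(a-1/(2i))L}$ primitive closed orbits, all of length within $e^{-iL}$ of $L$.

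A table with such a cluster is not in $\mathcal E_{i,a}$. So $\mathcal E_{i,a}$ misses a dense open subset of a neighborhood of each of its points, and is nowhere dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corr}]
Apply Theorem \ref{theo:cluster} with $0<\epsilon<h$ and with $A$ larger than the exponential growth rate of $f'$. Across the interval $[L-2e^{-AL},L+e^{-AL}]$, the function $f$ varies by $o(1)$, while $\pi$ increases by at least $e^{(h-\epsilon)L}$. So $|\pi-f|\geq\frac13e^{(h-\epsilon)L}$ at one of the two endpoints. Let $\epsilon\to0$.
\end{proof}

\end{document}
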